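\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\wM}{\widehat{M}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\nrd}{nrd}
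\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Non-vanishing of triple product $p$-adic $L$-functions for balanced weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenberg and Seveso attach to three finite slope families on a definite
quaternion algebra a $p$-adic $L$-function which interpolates square roots of
central triple product values in the balanced region. The substantial case of
their main theorem assumes that one of these values is non-zero. We prove this
assumption, for every prime $p$ and every tame level, whenever the local signs
allow it and at most one of the three families has complex multiplication. The
last condition cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathbf f=(\mathbf f_1,\mathbf f_2,\mathbf f_3)$ be three Coleman families
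over a product of discs $U_{\mathbf f}$, whose nebentypes have trivial product.
An arithmetic point $\underline k=(k_1,k_2,k_3)$ with even sum gives newforms
$f_{k_i}$ of weights $k_i+2$ and a central value
$L(f_{k_1}\times f_{k_2}\times f_{k_3},c_{\underline k})$. The point is
\emph{balanced} if each $k_i$ is at most the sum of the other two. Let
$D_{\underline k}$ be the product of the primes $\ell\ne p$ at which the local
sign is $-1$. For balanced weights and forms which are old at $p$, the global
sign is $+1$ exactly when $D_{\underline k}$ is the discriminant of a definite
quaternion algebra $B$.

In this situation M.~Greenberg and Seveso \cite{GS} interpolate the trilinear
period on $B^\times$ by a $p$-adic $L$-function $\cL$. The last part of their main
theorem rests on an alternative: either all the central values vanish, or one of
them is non-zero at a point where the Euler factors at $p$ are non-zero. In the
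second case they deduce that $D_{\underline k}$ is constant, and that there is a
family of global test vectors, on a Zariski open set. They expect these
conclusions to be unconditional. This asks for the triple product analogue of
R.~Greenberg's conjecture \cite{Gr} that central values in a $p$-adic family are
generically non-zero when the sign permits it.

The interpolation formula has since been made explicit for Hida families by Hsieh
\cite{Hs}, and extended to more ramified levels by Dall'Ava and Horawa \cite{DH}.
As far as we know, $\cL\neq0$ has only been available when a non-zero value can be
exhibited, or when two of the families have complex multiplication (CM) by the
same field. In the latter case $\cL$ factors into anticyclotomic $L$-functions, to
which the methods of Vatsal and Cornut \cite{Va,CV} apply. We treat the general
case. The precise definitions are in \S\S\ref{S2}--\ref{S3}.

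\begin{theorem}\label{main}
Let $B$ be a definite quaternion algebra over $\Q$, split at $p$. Let
$C_1,C_2,C_3$ be finite slope families on $B^\times$ whose central characters
have trivial product. Assume that $B$ is the algebra selected by the local signs
at one balanced arithmetic point, and that at most one $C_i$ has CM. Then, for
every sufficiently small tame level, $\cL$ is not identically zero on
$C_1\times C_2\times C_3$. The central value is non-zero at every balanced
arithmetic point outside a nowhere dense analytic subset.
\end{theorem}

There is no condition on $p$, the slopes, the tame conductors or the residual
representations, and the families may coincide. To return to the setting of
\cite{GS}, suppose that $D=D_{\underline k}$ has an odd number of prime factors
for one balanced $\underline k$, and transfer $\mathbf f$ to $B^\times$ as in
\cite{Ch}. We obtain the following.

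\begin{itemize}
\item[$(A)$] We have $D_{\underline k'}=D$ for every balanced arithmetic
$\underline k'\in U_{\mathbf f}$. This is a standard rigidity property, proved in
Lemma \ref{types}.
\item[$(B)$] If at most one $\mathbf f_i$ has CM, the second alternative of
\cite{GS} holds. There is a quaternionic family which specializes to a global
test vector at all the balanced arithmetic points of a dense Zariski open subset
of $U_{\mathbf f}$.
\end{itemize}

With two CM families $\cL$ can vanish identically although the sign is $+1$
(Example \ref{CM}). We do not determine for which such triples this happens.

Here is the plan of the proof. If $\cL=0$, the period vanishes on all triples of
weight two members of the families. These form very thin sets of modular forms.
We enlarge two of them to sets of positive density on which the period still
vanishes, and then get a contradiction from Ratner's theorem (\S\ref{S4}). The
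enlargement is by $p$-adic closure, which preserves the vanishing (\S\ref{S5}).
The closure of a non-ordinary family has positive density. That of a Hida family
does not, and we must first adjoin its Galois conjugates. An induction on the
level at $p$, based on Colmez's functor, shows that one family may be conjugated
while the other is kept fixed (\S\ref{S6}). Hida's theorem on Hecke fields
\cite{Hi} provides enough conjugates when there is no CM.

Several ideas are borrowed. Ratner's theorem was brought to non-vanishing
problems by Vatsal \cite{Va}, and Galois conjugation is central in Rohrlich's
work \cite{Ro}. Harris's theorem on Iwasawa modules was applied to automorphic
multiplicities by Calegari and Emerton \cite{CE}. Section \ref{S5} was suggested
by the absence of universal norms for non-ordinary representations (see
\cite{Be}), and the vectors used in \S\ref{S6} are close to Nelson's $p$-adic
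microlocal lifts \cite{Ne}.

\section{Modular forms and $p$-adic families}\label{S2}

\subsection{Forms of weight two}
Fix $\overline\Q_p\simeq\mathbb C$. We write $v$ for the $p$-adic valuation and
$|\cdot|$ for the complex absolute value. Let $E/\Q_p$ be a finite extension,
enlarged when necessary, with integers $\cO$, uniformizer $\varpi$ and residue
field $\mathbb F$. Set $G=B_p^\times=\GL_2(\Q_p)$ and
\[
t=\mat p001,\quad N_a=\mat1{p^a\Z_p}01,\quad \overline N_b=\mat10{p^b\Z_p}1,
\quad T=\mat{\Q_p^\times}001 .
\]
Let $T_0,T_m\subset T$ correspond to $\Z_p^\times$ and $1+p^m\Z_p$, and put
$\gamma=1+2p\in T_0$. The operator $U=\sum_{n\in N_0/N_1}nt$ acts on
$N_0$-invariants. Let $J_n\subset\SL_2(\Z_p)$ be the principal congruence subgroup
of level $p^n$, and $J=J_2$.

Give $X=B^\times\backslash B_f^\times$ its invariant probability measure. Let $Z_f$
be the centre of $B_f^\times$ and $\omega$ a finite order character of
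$Z_f/\Q^\times$. The tame level $K=\prod_{\ell\ne p}K_\ell$ is maximal outside a
finite set $S_0$ containing the primes ramified in $B$. We take it small enough
that $\omega$ is trivial on $K\cap Z_f$ and on $\nrd K$, and that
$K\GL_2(\Z_p)Z_f/Z_f$ acts freely on $X/Z_f$. Let $\wM(\omega)$ be the Banach space
of continuous functions $X/K\to E$ with central character $\omega$. As a
representation of $J$ it is a finite sum of copies of $C(J,E)$. In particular its
closed $J$-stable subspaces satisfy the descending chain condition.

The subspace $M(\omega)$ of locally constant functions is, over $\overline\Q_p$,
the multiplicity free sum of the spaces $\pi^K$, for $\pi$ automorphic of weight
two. Apart from finitely many characters, these $\pi$ are infinite dimensional and
tempered at every finite place; we call them \emph{cuspidal}.

\subsection{Families}
For an affinoid algebra $R$ and a continuous character
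$\xi:\Q_p^\times\to R^\times$, put $\kappa=\xi^2\omega_p^{-1}$. Let $I(\xi)$ be the
locally analytic principal series on $\PP^1(\Q_p)$ given on the affine line by
\begin{equation}\label{action}
(gF)(x)=\kappa(a+cx)\,(\omega_p\xi^{-1})(\det g)\,F\Big(\frac{b+dx}{a+cx}\Big),
\qquad g=\mat abcd .
\end{equation}
Then $U1_{\Z_p}=\xi(p)1_{\Z_p}$. An \emph{eigenform} is a continuous $R[G]$-linear
map $\Phi:I(\xi)\to\wM(\omega)\widehat\otimes R$. Put
$\mathrm N(y)=\nrd(y_p)|\nrd y|_f\in\Z_p^\times$ for $y\in X$. Restriction to
functions supported on $\Z_p$, followed by a twist by a character of $\mathrm N$,
identifies eigenforms with the distribution valued forms of \cite{GS} of weight
$\kappa$ and $U_p$-eigenvalue $\xi(p)$. Indeed such a form has a unique extension
compatible with the Atkin--Lehner element, and the eigenvalue equation expresses
its $\GL_2(\Z_p)$-equivariance. The twist only serves to keep the central
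character fixed.

The characters $\xi$ and the Hecke eigenvalues of eigenforms are the points of the
eigencurve \cite{Bu}, which we view over the space $\mathcal W$ of characters
$\xi|_{\Z_p^\times}$. A \emph{family} $C$ is the normalization of a geometrically
irreducible component. The eigenforms with the tautological eigenvalues form a
non-zero vector bundle $\cM_C$ on $C$, on which the tame Hecke algebra acts. As it
is locally the kernel of a map of vector bundles on a smooth curve, its fibre at
$x$ embeds in the space of eigenforms at $x$. The family is \emph{ordinary} if the
slope $v(\xi(p))$ is zero on it.

A point $x$ is \emph{arithmetic} of weight $k\geq0$ if $\kappa(u)=u^k$ near $1$ and
its slope is less than $k+1$. Fix a character $\tau$ of $\Z_p^\times$ with
$\tau(u)^2=u$ near $1$. By the control theorem, an eigenform $\Phi$ at $x$ is
determined by its restriction to the locally polynomial functions of degree at most
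$k$. On these, $\tau^k(\mathrm N)\Phi$ takes values in the classical forms of weight
$k+2$ of an infinite dimensional automorphic representation $\pi_x$. Put
$\sigma_{x,\ell}=\pi_{x,\ell}\otimes\tau^{-k}(\mathrm N)$ for $\ell\ne p$. A family
\emph{has CM} if all its $\pi_x$ do.

Call $x$ \emph{regular} if it is arithmetic of weight $0$ and $\kappa$ is ramified.
Then $\pi_{x,p}$ is the smooth principal series $I^\infty(\xi)\subset I(\xi)$, and
$|\xi(p)|=p^{1/2}$. Let $\Sigma(\omega)$ be the set of the $\pi_x$ with $x$ regular,
and $\Sigma(C)$ the subset coming from $C$. The two characters $\xi$ attached to a
principal series have slopes adding up to $1$. So $\Sigma(\omega)$ consists of all
$\pi$ in $M(\omega)$ for which $\pi_p$ is induced from two characters with ramified
ratio. The \emph{level} $n(\pi)$ is the exponent of the conductor of $\kappa$. We
have $\dim\pi_p^{J_n}\geq p^n$ for $n\ge n(\pi)$, and only finitely many $\pi$ have
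a given level.

\begin{lemma}\label{etale}
At a regular point $x$ the eigencurve is \'etale over $\mathcal W$, and the fibre of
$\cM_C$ is $\mathrm{Hom}_G(I^\infty(\xi),\pi_x^K)$.
\end{lemma}

\begin{proof}
The localization at $x$ of the module of finite slope forms is free over the local
ring of $\mathcal W$. By the control theorem and multiplicity one its fibre is the
stated space, on which the tame Hecke algebra acts absolutely irreducibly. By
Burnside and Nakayama this algebra generates all endomorphisms of the
localization. Hence the operators defining the eigencurve act on it by scalars.
\end{proof}

\subsection{Large sets}\label{SSlarge}
Let $w=\xi(\gamma)-1$ be the coordinate on the discs of $\mathcal W$. By
\cite[Theorem 1.3]{LWX}, over the boundary annuli the eigencurve is a disjoint
union of pieces, finite and flat of bounded degree over an annulus, on each of
which $v(\xi(p))/v(w)$ is bounded. It follows that $\Sigma(C)$ is infinite for every
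$C$, and that the regular points are defined over extensions of $E$ of bounded
residue degree.

Call $\cA\subset\Sigma(\omega)$ \emph{large} if it is stable under
$\Gal(\overline\Q_p/E)$ for some $E$ and
\[
\limsup_{n\to\infty}\ p^{-n}\,\#\{\pi\in\cA:n(\pi)=n\}=\infty .
\]
The group $\Gal(\overline\Q/\Q)$ acts on the values of locally constant functions
$X\to\overline\Q$. It thus permutes the representations of weight two, preserving
levels.

\begin{lemma}\label{large}
$(1)$ A non-ordinary family $C$ meets infinitely many of the above pieces, and
$\Sigma(C)$ is large.

$(2)$ If $C$ is ordinary without CM and $\mathfrak G\subset\Gal(\overline\Q/\Q)$ is
an open subgroup fixing $\omega$, then $\mathfrak G\Sigma(C)$ is large.
\end{lemma}

\begin{proof}
$(1)$ By the Jacquet--Langlands correspondence, the spectral curve of $C$ comes from
a component of a Coleman--Mazur eigencurve. If it has finite degree, it is finite
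over a disc by \cite[Theorem 1.1]{HN}. The norm of $\xi(p)$ then has constant
valuation, which tends to $0$ at the boundary, so $C$ is ordinary. Thus a
non-ordinary $C$ meets infinitely many pieces. For large $n$ each piece contributes
at least $cp^n$ regular points of level $n$, with $c>0$ independent of the piece,
and each $\pi$ comes from at most two points.

$(2)$ Hida \cite{Hi} proves, for every $p$, that the Hecke fields of the weight two
members of such a family have unbounded degree over $\Q(\mu_{p^\infty})$. A member
of level $n$ for which this degree is $d$ has $\gg dp^n$ conjugates under
$\mathfrak G$.
\end{proof}

\subsection{Local types}\label{SStypes}
For $\ell\ne p$ consider the irreducible representations of $B_\ell^\times$ with
central character $\omega_\ell$, infinite dimensional if $B_\ell$ is split. Divide
them into \emph{classes}. A square integrable one is alone in its class. The class
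of a principal series $\chi_1\boxplus\chi_2$ consists of the irreducible
$\chi_1\mu\boxplus\chi_2\mu^{-1}$ with $\mu$ unramified.

Each class is cut out by conditions $e\sigma\ne0$, $e'\sigma=0$, for idempotents
$e,e'$ of the Hecke algebra. If $\sigma$ is supercuspidal or $B_\ell$ is a division
algebra, $e$ is a matrix coefficient. For a principal series, $e$ is attached to the
character $\chi_1(a)\chi_2(d)$ of $\Gamma_0(\ell^c)$, where $\ell^c$ is the conductor
of $\chi_1/\chi_2$ (after a twist making $\chi_1$ trivial). In these cases $e'=0$.
For $\mathrm{St}\otimes\chi$, take the character by which the normalizer of the
Iwahori subgroup acts on the twisted new vector for $e$, and $\chi\circ\det$ on
$\GL_2(\Z_\ell)$ for $e'$. We shrink $K$ so that the idempotents in use are
bi-invariant.

\begin{lemma}\label{types}
The class of $\sigma_{x,\ell}$ is the same at all the arithmetic points of a family
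$C$.
\end{lemma}

\begin{proof}
The fibre of $\cM_C$ at $x$ is a non-zero multiple of $\sigma_{x,\ell}^{K_\ell}$, and
the ranks of $e$ and $e'$ on $\cM_C$ are constant.
\end{proof}

A cuspidal $\pi$ is \emph{of type $C$} if its components away from $p$ lie in these
classes. From now on we fix families $C_1,C_2,C_3$ with $\omega_1\omega_2\omega_3=1$,
and assume the sign condition of Theorem \ref{main}, which means:
\begin{itemize}
\item[(H)] for every $\ell\ne p$ there is a non-zero $B_\ell^\times$-invariant form
on $\sigma_1\otimes\sigma_2\otimes\sigma_3$, with $\sigma_i$ in the class of $C_i$.
\end{itemize}
The choice of the $\sigma_i$ is immaterial, because such a form always exists when
one of them is a principal series \cite{Pr}.

Let $\Theta_{i,\ell}$ be the compact set of tempered members of the class of $C_i$.
Let $\theta_\sigma(g)$ be the trace of the compression of $\sigma(g)$ to
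$\sigma^{K_\ell}$, and put
\[
\alpha_\ell(\sigma_1,\sigma_2,\sigma_3)=\int_{B_\ell^\times/\Q_\ell^\times}
\theta_{\sigma_1}\theta_{\sigma_2}\theta_{\sigma_3}\,dg,\qquad \vol(K_\ell)=1 .
\]
By temperedness this converges absolutely and uniformly on $\prod_i\Theta_{i,\ell}$.
It is the trace on $K_\ell$-fixed vectors of Ichino's local form, which is positive
semidefinite, and non-zero by (H) \cite[\S6.4]{SV}. For $\ell\notin S_0$ it is a
ratio of local $L$-values, hence positive \cite[\S2]{Ich}. By compactness,
$\alpha_\ell>0$ on $\prod_i\Theta_{i,\ell}$ for every $\ell\neq p$ once $K$ is
sufficiently small. We fix such a $K$.

\section{The $p$-adic trilinear form}\label{S3}

By \eqref{action}, the function
\[
\Delta(x_1,x_2,x_3)=\prod_{i<j,\ \{i,j,k\}=\{1,2,3\}}
(\xi_i\xi_j\xi_k^{-1}\omega_{k,p})(x_i-x_j)
\]
defines a $G$-invariant section over the set of distinct triples in
$\PP^1(\Q_p)$. This set is a torsor under $\mathrm{PGL}_2(\Q_p)$. Let $\eta$ be a
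locally constant function with compact support on it, and let $\Phi_i$ be
eigenforms. The restriction of $(\Phi_1\otimes\Phi_2\otimes\Phi_3)(\eta\Delta)$ to
the diagonal $X\subset X^3$ is locally constant, so we can integrate it. The result
is $G$-invariant in $\eta$, whence
\[
\int_X(\Phi_1\otimes\Phi_2\otimes\Phi_3)(\eta\Delta)
=\cL(\Phi_1,\Phi_2,\Phi_3)\int\eta .
\]
This defines $\cL:\cM_{C_1}\boxtimes\cM_{C_2}\boxtimes\cM_{C_3}\to
\cO_{C_1\times C_2\times C_3}$. Each kernel $\Delta^\circ_{i}$ of \cite[\S5]{GS} is
Iwahori invariant and supported on one Iwahori orbit of distinct triples, so it is
a unit multiple of some $\eta\Delta$. Hence, on eigenforms, each form $\cL_{p,i}$ of
\cite{GS} is a unit multiple of $\cL$.

A triple $x$ of arithmetic points is balanced if the numbers $(k_i+k_j-k_l)/2$, for
$\{i,j,l\}=\{1,2,3\}$, are non-negative integers. Then $\tau^{k_1+k_2+k_3}(\mathrm N)$
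comes from an algebraic Hecke character. Twisting $\bigotimes\pi_{x_i}$ by its
inverse gives a self-dual $L$-function $L(s,\Pi_x)$.

\begin{proposition}\label{interp}
$(1)$ If $x$ is balanced and $\cL_x\ne0$, then $L(1/2,\Pi_x)\ne0$.

$(2)$ If the $x_i$ are regular and $\cL_x=0$, then the period
$\int_X\phi_1\phi_2\phi_3$ vanishes for all $\phi_i\in\pi_{x_i}^K$.
\end{proposition}

\begin{proof}
In $(1)$, $\eta\Delta$ is locally a polynomial of degree at most $k_i$ in the $i$-th
variable. So $\cL_x$ is a trilinear period of classical vectors of $\Pi_x$, and we
apply \cite{HK} or \cite{Ich}.

In $(2)$, by Lemma \ref{etale} we must show that an invariant form on
$\bigotimes I^\infty(\xi_i)$ is zero if it kills the sections supported on the open
orbit. An orbit carries an invariant form only if its stabilizer acts on the fibre
by the modulus character. Let $\delta$ be the modulus of the Borel subgroup. On the
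three orbits with toric stabilizer the fibre character has absolute value
$\delta^{\pm1/2}\ne1$. On the closed orbit it has absolute value
$\delta^{3/2}\ne\delta$.
\end{proof}

Once a cuspidal $\pi_3$ in $M(\omega_3)$ has been fixed, we write $\pi_1\perp\pi_2$ if
the period vanishes on $\pi_1^K\otimes\pi_2^K\otimes\pi_3^K$. For sets,
$\cA\perp\cB$ means that this holds for all pairs.

\section{Periods on sets of positive density}\label{S4}

\subsection{An application of Ratner's theorem}
Call a set $\cF$ of cuspidal representations \emph{full} if
$\bigoplus_{\pi\in\cF}\pi^{KJ_n}$ contains a copy of a subrepresentation of
codimension $o(p^{3n})$ of the regular representation of $J/J_n$.

\begin{theorem}\label{mixing}
Let $\pi_3$ be of type $C_3$, and for $i=1,2$ let $\cF_i$ be a full set of
representations of type $C_i$. Then $\cF_1\not\perp\cF_2$.
\end{theorem}

\begin{proof}
Suppose that $\cF_1\perp\cF_2$. We work over $\mathbb C$. Put
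$\Theta_i=\prod_{\ell\ne p}\Theta_{i,\ell}$, $q_n=[J:J_n]$ and
$H=B_f^{\times,p}/Z_f^p$, with $\vol(K)=1$. For a continuous function $u_i$ on
$\Theta_i$ set
\[
k_i(x,y)=q_n^{-1}\sum_{\pi\in\cF_i}u_i(\pi)\sum_\phi\phi(y)\overline{\phi(x)},
\qquad F_i(x,g,j)=k_i(x,xgj),
\]
where $\phi$ runs over an orthonormal basis of $\pi^{KJ_n}$, $g$ represents an element
of $H$ and $j\in J_m/J_n$. Then $\iint|k_i|^2=O(q_n^{-1})$.

Let $\Omega\subset H$ be compact and bi-$K$-invariant. For large $m$ the maps
$\Omega\times J_m\to X/Z_f$, $(g,j)\mapsto xgj$, are all injective. Indeed a failure
gives a non-trivial element of $B^\times/\Q^\times$ which lies in a fixed compact set,
hence in a finite set, and is close to $1$ at $p$. Therefore
\begin{equation}\label{bessel}
\|F_i\|_\Omega^2:=\int_X\int_\Omega\sum_{j\in J_m/J_n}|F_i|^2\,dg\,dx=O(1),
\end{equation}
with a constant independent of $\Omega$, $m\geq m(\Omega)$ and $n\geq m$. We write
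$\Lim$ for $\lim_m\lim_n$, both limits being taken along a fixed non-principal
ultrafilter.

\smallskip\noindent\emph{Step 1. Put $F_i^0=\int_XF_i\,dx$. Then
$\Lim\|F_i-F_i^0\|_\Omega=0$.}
We drop the index $i$. Let $\ell$ be so large that $\ell\notin S_0$ and the component
of $\Omega$ at $\ell$ is $K_\ell$. For $a,b\in B_\ell^\times$ put
$F_{a,b}(x,g,j)=k(xa,xbgj)$. Its norm depends only on the distance between $a$ and $b$
in the tree. At distance two it equals $\epsilon_\ell/\sqrt{\ell(\ell+1)}$, where
$\epsilon_\ell=\|F\|_{\Omega_\ell}$ and
$\Omega_\ell=\Omega K_\ell\mat{\ell^2}001K_\ell$. The $\Omega_\ell$ are disjoint, so
$\sum_\ell\Lim\epsilon_\ell^2<\infty$ by \eqref{bessel}.

Let $s$ and $s'$ run over the cosets defining the Hecke operator $\mathsf T_\ell$ and
its adjoint. We have $\sum_sk(x,ys)=\sum_{s'}k(xs',y)$. For one of the cosets $s_0$
of $\mathsf T_\ell$, this gives $\sum_sF_{s_0,s}=\sum_{s'}F_{s_0s',1}$. The left side
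is $F(\cdot\,s_0)$ plus $\ell$ terms at distance two. The right side is $F$ plus $\ell$
such terms. Hence
\[
\|(\ell+1)^{-1}\mathsf T_\ell F-F\|_\Omega\le2\epsilon_\ell ,
\]
with $\mathsf T_\ell$ acting in the variable $x\in X/Z_f$. On the orthogonal complement
of the characters, $\|\mathsf T_\ell\|\le2\sqrt\ell$. The characters which can occur in
$F$ are quadratic and lie in a finite set depending only on $\Omega$. A non-trivial one
has eigenvalue $-(\ell+1)$ for infinitely many $\ell$. Letting $\ell\to\infty$ proves
the claim.

\smallskip\noindent\emph{Step 2. Put $\beta(g)=\Lim\sum_jF_1^0(g,j)F_2^0(g,j)$. Then
$\beta$ is integrable and}
\begin{equation}\label{identity}
\int_H\theta_{\pi_3}(g)\beta(g)\,dg=0 .
\end{equation}
Here $\theta_\pi=\prod_{\ell\neq p}\theta_{\pi_\ell}$. Integrability follows from
\eqref{bessel}. The measures $q_nk_1k_2\,dx\,dy$ on $X^2$ have bounded total variation;
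let $\nu$ be their weak limit. By assumption $\nu$ kills $h(y)\overline{h(x)}$ for every
$h\in\pi_3^K$. So, for a unipotent one parameter subgroup $N'=\{n'(b)\}$ of $G$, it kills
\[
\Psi_r(x,y)=p^{-r}\int_{p^{-r}\Z_p}h(yn'(b))\overline{h(xn'(b))}\,db .
\]

We use the following case of Ratner's theorem (\cite{Ra}; see \cite[\S2]{CV}). Let
$\Gamma,\Gamma'$ be cocompact lattices in $\SL_2(\Q_p)$ such that $\Gamma'$ is not
commensurable with $u^{-1}\Gamma u$ for any $u\in N'$. Then the diagonal $N'$-orbit of
the origin is equidistributed in
$\Gamma\backslash\SL_2(\Q_p)\times\Gamma'\backslash\SL_2(\Q_p)$. We apply it to the
stabilizers of $xK$ and $yK$. The first has commensurator
$x_p^{-1}B^\times\Q_p^\times x_p$ in $G$, and $h$ has mean zero on every
$\SL_2(\Q_p)$-orbit. So $\Psi_r(x,y)\to0$ unless $y\in xN'Z_fB_f^{\times,p}$.

Let $\cG=\{(x,y):y\in xZ_fB_f^{\times,p}\}$. Since $B^\times$ is countable, a point
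outside $\cG$ is exceptional for only countably many $N'$. By Fubini's theorem we can
choose $N'$ so that the exceptional points outside $\cG$ form a $|\nu|$-null set.
Dominated convergence gives $\int_\cG\Psi_r\,d\nu\to0$.

On the other hand, $\{y\in x\Omega Z_f\}$ is the intersection of the open and closed
sets $\{y\in x\Omega J_mZ_f\}$. Step 1, \eqref{bessel} and the Cauchy--Schwarz
inequality therefore give, as $\Omega$ exhausts $H$,
\[
\int_\cG\Psi_r\,d\nu=c_0\int_H\beta(g)\int_X\Psi_r(x,xg)\,dx\,dg
=c_0\int_H\beta(g)\langle gh,h\rangle\,dg ,
\]
where $c_0>0$ compares the Haar measures. This is independent of $r$, so it is zero.
Summing over an orthonormal basis of tame vectors, with the component of $h$ at $p$
fixed, gives \eqref{identity}.

\smallskip\noindent\emph{Step 3. A positive measure.}
Let $\chi_{\pi}$ be the character of $J$ on $\pi_p^{J_n}$, so that
$F_i^0=q_n^{-1}\sum_\pi u_i(\pi)\theta_\pi(g)\chi_{\pi}(j)$. Give the pair
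$(\pi_1,\pi_2)\in\cF_1\times\cF_2$ the mass
\[
q_n^{-2}\sum_{j\in J_m/J_n}\chi_{\pi_1}(j)\chi_{\pi_2}(j)
=q_n^{-2}[J_m:J_n]\dim\big(\pi_{1,p}^{J_n}\otimes\pi_{2,p}^{J_n}\big)^{J_m}\ \geq0 .
\]
Let $\rho$ be the $\Lim$ of the resulting measures on $\Theta_1\times\Theta_2$. If $R$ is
the regular representation of $J/J_n$ and $R'$ is any representation, then
$[J_m:J_n]\dim(R\otimes R')^{J_m}=q_n\dim R'$. As $M(\omega_i)^{J_n}$ is a fixed multiple
of $R$, the measure $\rho$ is finite. As the $\cF_i$ are full,
$\int\theta_{\sigma_1}(1)\theta_{\sigma_2}(1)\,d\rho\geq1$, so $\rho\neq0$.

For $c\in K\backslash H/K$ put $P_c(\sigma)=\vol(c)^{1/2}\theta_\sigma(c)$, with
representatives chosen prime by prime. Put $b_i(c)=\vol(c)\Lim\sum_j|F_i^0(c,j)|^2$,
computed for $u_i=1$. By \eqref{bessel} and Cauchy--Schwarz,
\begin{equation}\label{l2}
\sum_cb_i(c)<\infty,\qquad
\Big|\int P_c\otimes P_{c'}\,d\rho\Big|^2\le b_1(c)b_2(c') .
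\end{equation}
Equation \eqref{identity} says that
$\sum_c\theta_{\pi_3}(c)\int u_1P_c\otimes u_2P_c\,d\rho=0$.

\smallskip\noindent\emph{Step 4. Conclusion.}
Let $S$ be a finite set of primes disjoint from $S_0\cup\{p\}$. Write $c=(c_0,a,d)$
according to $S_0$, $S$ and the remaining primes. Let $\alpha_{S_0}$ and $\alpha_S$ be the
products of the $\alpha_\ell(\cdot,\cdot,\pi_{3,\ell})$. For a continuous function $u$ on
$\prod_{\ell\in S}\Theta_{1,\ell}\times\Theta_{2,\ell}$ put
\[
\rho_d(u)=\int u\,\alpha_{S_0}\,(P_d\otimes P_d)\,d\rho .
\]
The $P_a\otimes P_{a'}$ span a dense space of such $u$. They are orthonormal for the
spherical Plancherel measure, which is a probability measure. Expand $u$ in this basis
and $\alpha_{S_0}$ as a sum over $c_0$. Then \eqref{l2} and Cauchy--Schwarz give
\[
|\rho_d(u)|\le\theta_{\pi_3}(1)\,\|u\|_\infty\sqrt{B_1(d)B_2(d)},\qquad
B_i(d)=\sum_{c_0,a}b_i(c_0,a,d).
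\]
Summing first over $(c_0,a)$ in the identity of Step 3, we get
$\sum_d\theta_{\pi_3}(d)\rho_d(u\alpha_S)=0$, where $\theta_{\pi_3}(d)$ is the spherical
function and has absolute value at most $1$. This holds for $u=u_1\otimes u_2$, hence by
the bound for every continuous $u$. Taking $u=1/\alpha_S$ yields
\[
0<\int\alpha_{S_0}\,d\rho\le\theta_{\pi_3}(1)
\Big(\sum_{d\ne1}B_1(d)\Big)^{1/2}\Big(\sum_{d\ne1}B_2(d)\Big)^{1/2}.
\]
The right side tends to $0$ as $S$ grows, by \eqref{l2}. This is a contradiction.
\end{proof}

\subsection{The closure of a large set}
If $\cA\subset\Sigma(\omega)$ is stable under $\Gal(\overline\Q_p/E)$, then
$\sum_{\pi\in\cA}\pi^K$ is defined over $E$. Let $\widehat\cA$ be its closure in
$\wM(\omega)$. Harris's theorem \cite[Theorem 2.1]{BLLS} states that, for a finitely
generated $\cO[[J]]$-module $Q$ of rank $r$, the coinvariants $Q_{J_n}$ have $\cO$-rank
$r[J:J_n]+O(p^{2n})$.

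\begin{proposition}\label{plus}
Let $\cA\subset\Sigma(\omega_i)$ be large and of type $C_i$. There is a set $\cA^+$ of
cuspidal representations such that:
\begin{itemize}
\item[$(1)$] $\cA^+$ is full and of type $C_i$, and $\pi^K\subset\widehat\cA$ for
$\pi\in\cA^+$;
\item[$(2)$] there is a closed $G$-stable subspace $\cN\subset\wM(\omega_i^{-1})$ whose
locally constant vectors are exactly the $\psi$ with $\int_X\phi\psi=0$ for all
$\phi\in\pi^K$, $\pi\in\cA^+$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $e$ be the product over $S_0$ of the idempotents $e$ of \S\ref{SStypes}. Since $\cA$
is large, $p^{-2n}\dim(e\widehat\cA)^{J_n}$ is unbounded. By Harris's theorem the dual of
the unit ball of $e\widehat\cA$ has positive rank, so it has a non-zero map to
$\cO[[J]]$. Dually, there is a non-zero continuous $J$-map $A:C(J,E)\to e\widehat\cA$. In
the coordinates $\wM(\omega_i)\simeq\bigoplus_sC(J,E)$ it is given by measures $a_s$:
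\[
A(f)_s(j)=\int f(j'j)\,da_s(j') .
\]
By Harris's theorem for $\cO[[J]]$ modulo a non-zero $a_s$, the kernel of $A$ on
$C(J/J_n)$ has dimension $O(p^{2n})$. Composing $A$ with a polynomial in one
$\mathsf T_\ell$ which kills the characters and no cusp form, we may assume that
$A(C^\infty(J))$ is cuspidal. Let $\cA^+$ be the set of $\pi$ to which $A(C^\infty(J))$
projects non-trivially. Then $\bigoplus_{\cA^+}\pi^K$ is the span of $A(C^\infty(J))$
under $G$ and the tame Hecke algebra. Moreover $e\pi\neq0$ for $\pi\in\cA^+$, and the
idempotents $e'$ kill $\widehat\cA$. This proves $(1)$.

For locally constant $\psi$, the integral $\int_XA(f)\psi$ is a fixed multiple of
$\int_Jf\cdot A^*\psi$, where $A^*\psi(j)=\sum_s\int\psi_s(j'^{-1}j)\,da_s(j')$. The map
$A^*$ is continuous for the supremum norm. Take for $\cN$ the intersection of the
$G$-translates of the spaces $\ker(\mathsf TA)^*$, as $\mathsf T$ runs over the tame
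Hecke operators.
\end{proof}

\begin{corollary}\label{key}
If $\pi_3$ is of type $C_3$ and $\cA_i$ is large of type $C_i$ for $i=1,2$, then
$\cA_1^+\not\perp\cA_2$.
\end{corollary}

\begin{proof}
Otherwise $\pi^K\cdot\pi_3^K\subset\cN$ for $\pi\in\cA_2$, where $\cN$ is attached to
$\cA_1$. Multiplication is continuous, so $\widehat{\cA}_2\cdot\pi_3^K\subset\cN$. Hence
$\cA_1^+\perp\cA_2^+$, contrary to Theorem \ref{mixing}.
\end{proof}

\section{Vanishing of periods and $p$-adic closure}\label{S5}

The period is not $p$-adically continuous, because the Haar distribution is unbounded.
We show that its vanishing along a family is nevertheless a closed condition. Let
$C_2^\vee$ be the twist of $C_2$ by $\omega_2^{-1}\circ\nrd$, so that $\Sigma(C_2^\vee)$
consists of the contragredients of the members of $\Sigma(C_2)$. The \emph{eigenspace} of
a regular point $x$ is the subspace of $\pi_x^{KN_0}$ on which $T_0$ acts by $\xi$ and
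$U$ by $\xi(p)$. Let $\mathrm{pr}_x$ be the spectral projection onto it.

\begin{lemma}\label{jacquet}
Let $x\in C_2^\vee$ and $x_3\in C_3$ be regular, $\pi_3=\pi_{x_3}$, and let $\pi$ be
cuspidal in $M(\omega_1)$. Then $\pi\perp\pi_x^\vee$ if and only if
$\mathrm{pr}_x(\phi h)=0$ for all $\phi\in\pi^{KN_0}$ and all $h$ in the eigenspace of
$x_3$.
\end{lemma}

\begin{proof}
Only the sufficiency needs proof. Fixing tame vectors, multiplication gives a $G$-map
$\pi_p\otimes\pi_{3,p}\to\pi_{x,p}$. Let $\lambda$ be its composite with the
eigenfunctional on the Jacquet module of $\pi_{x,p}$ belonging to $x$. It suffices to show
that $\lambda=0$. Averaging over $N_0$, we see that $\lambda$ kills $\pi_p\otimes h_p$. By
the Kirillov model, the span of $h_p$ under the Borel subgroup contains the kernel of the
map to the Jacquet module. So $\lambda$ factors through the tensor product of the Jacquet
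modules of $\pi_p$ and $\pi_{3,p}$. There the eigenvalues of $t$ have absolute value at
most $p^{-1}$, by temperedness. But $\lambda$ has an eigenvalue of absolute value
$p^{-1/2}$.
\end{proof}

\subsection{Ordinary families}

\begin{proposition}\label{ordinary}
Let $C_2$ and $C_3$ be ordinary and fix $\pi_3\in\Sigma(C_3)$. There is a $T$-stable,
finitely generated $\cO[[T_0]]$-module $\cZ$ of continuous linear forms on $\wM(\omega_1)$
such that, for every cuspidal $\pi$:
\begin{itemize}
\item[$(1)$] $\cZ$ kills $\pi^K$ if and only if $\pi\perp\Sigma(C_2)$;
\item[$(2)$] for $m$ larger than a constant, $\cZ$ kills $\pi^{KT_m}$ if $\pi\perp\pi'$
for all $\pi'\in\Sigma(C_2)$ of level at most $m$;
\item[$(3)$] the restriction of $\cZ$ to a $T_0$-eigenspace of $\pi^K$ has finite rank,
and the eigenvalues of $t$ on it have absolute value $1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $O$ be the image of $e^{\rm ord}=\lim U^{n!}$ on $\wM(\omega_2^{-1})^{N_0}$. By Hida
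theory its dual is finitely generated over $\cO[[T_0]][1/p]$, and $U$ is an isometric
automorphism of $O$. Let $O'$ be the closed span of the locally constant generalized
eigenforms in $O$ which do not belong to regular points of $C_2^\vee$. A regular point $x$
lies on only one component (Lemma \ref{etale}), and only finitely many weights of finite
order have $\kappa$ unramified. So, for regular $x\in C_2^\vee$, some element of the
ordinary Hecke algebra kills $O'$ and is non-zero at $x$. Hence a locally constant vector
of $O$ lies in $O'$ exactly when all these $\mathrm{pr}_x$ kill it.

For $N_0$-invariant functions $\phi,f$ we have
\begin{equation}\label{U}
U(t^{-1}\phi\cdot f)=\phi\cdot Uf .
\end{equation}
Let $h$ lie in the eigenspace of the ordinary point of $\pi_3$, with unit eigenvalue $u$.
For $\phi\in M(\omega_1)$ and large $r$ the function $t^{-r}\phi$ is $N_0$-invariant, and
by \eqref{U}
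\[
z_h(\phi)=(U/u)^re^{\rm ord}(t^{-r}\phi\cdot h)\in O/O'
\]
is independent of $r$. It has norm at most $\|\phi\|\|h\|$, so $z_h$ extends to
$\wM(\omega_1)$. It carries $t$ to $U/u$ and is $T_0$-equivariant up to a finite order
character. Let $\cZ$ be spanned by the $\lambda\circ z_h$, for $h$ in a basis and $\lambda$
in the unit ball of the dual of $O/O'$. Then $(1)$ is Lemma \ref{jacquet}. For $(2)$, the
product $t^{-r}\phi\cdot h$ only involves weights of conductor at most $p^m$. For $(3)$,
all the eigenvalues of $U$ involved have absolute value $p^{1/2}$.
\end{proof}

\subsection{Families of positive slope}
At the boundary of the weight space every family becomes ordinary, and a similar argument
applies.

\begin{proposition}\label{halo}
Let $C_2$ be non-ordinary, and suppose that the period vanishes on
$\Sigma(C_1)\times\Sigma(C_2)\times\Sigma(C_3)$. There are $\pi_3\in\Sigma(C_3)$ and a large
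$\cB\subset\Sigma(C_2)$ such that $\pi\perp\cB$ for every cuspidal $\pi$ with
$\pi^K\subset\widehat{\Sigma(C_1)}$.
\end{proposition}

\begin{proof}
Let $R_a$ be the product, over the discs of $\mathcal W$, of the rings
$\cO[[w]]\langle\varpi/w^a\rangle[1/w]$. Then $R_a[1/p]$ is the ring of bounded functions
on the annuli $0<v(w)\le v(\varpi)/a$, and $R=\bigcup R_a$ is $p$-adically separated. Let
$\mathbb S_a(\omega)$ consist of the functions $f:X/KN_0\to R_a$, with central character
$\omega$ and universal $T_0$-character, which have expansions
\[
f\big(y\mat10{2px}1\big)=\sum_mb_m(y)\,w^{\lfloor m/2\rfloor}\binom xm,
\qquad x\in\Z_p,\quad b_m(y)\to0 .
\]
Put $\mathbb S=\bigcup\mathbb S_a$. By \cite[\S3]{LWX}, in the Mahler basis the $(m,n)$
entries of $U$ lie in $(\varpi,w)^{\max(m-\lfloor n/p\rfloor,0)}$, and those of the Iwahori
subgroup lie in $(\varpi,w)^{\max(m-n,0)}$. So the Hecke operators act on $\mathbb S_a$,
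the operator $U$ is compact, and at each weight $\mathbb S_a$ has the same finite slope
part as Buzzard's locally analytic forms. These define the same eigencurve as before, the
arithmetic points being the same.

Fix an irrational $\lambda>0$. For large $a$, Riesz theory over $R_a$ \cite[\S2]{JN} splits
off from $\mathbb S_a$ the part of slope less than $\lambda v(w)$. This is a finite
projective module on which $U$ is invertible. Let $\mathbb D$ be its extension to $R$.
Enlarging $a$, we may assume that the corresponding part of the reduced eigencurve is
\'etale over the annuli. The part lying on a given family is then cut out by an idempotent
on $\mathbb D[1/p]$; it is bounded because monic factors of a monic polynomial with bounded
coefficients have bounded coefficients. We apply this to $(C_2^\vee,\lambda_2)$ and
$(C_3,\lambda_3)$. We obtain annuli $V_i$, modules $\mathbb D_i$ and projectors
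$\varepsilon_i:\mathbb S\to p^{-d}\mathbb D_i$, for some $d$.

Let $\phi\in M(\omega_1)^{N_0}$ be $\cO$-valued, with $T_0$-components $\phi_\chi$. For
$f\in\mathbb S(\omega_3)$ define, weight by weight,
\[
(m_\phi f)_\xi=\sum_\chi\phi_\chi\,f_{\xi\chi^{-1}} .
\]
We claim that $2m_\phi f\in\mathbb S(\omega_2^{-1})$, with no further denominator. At a
point $y$, the operator $m_\phi$ multiplies a measure on $T_0$ by $u\mapsto\phi(yu^{-1})$.
It is thus a combination of the operators of restriction to the cosets of some $T_n$, with
coefficients which are locally constant $\cO$-valued functions of $y$. These operators act
continuously on $R_a$ for suitable large $a$, because $R_a$ is free with basis $(1+w)^i$,
$i<p^n$, over the analogous ring in $(1+w)^{p^n}-1$. The factor $2$ accounts for the two
discs when $p=2$. Finally, a locally constant function has exponentially decreasing Mahler
coefficients, so multiplication by it preserves the expansions above for large $a$. This
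proves the claim.

Put $z(\phi)=\varepsilon_2m_\phi\varepsilon_3:\mathbb D_3\to p^{-2d-1}\mathbb D_2$. By
\eqref{U}, $z(\phi)=U^rz(t^{-r}\phi)U^{-r}$. This formula extends $z$ linearly to
$M(\omega_1)$, with the same denominator on all $\cO$-valued $\phi$. Hence $\ker z$ is closed
in $M(\omega_1)$ for the supremum norm. If $\phi$ belongs to the span of $\Sigma(C_1)$, then
by hypothesis $z(\phi)f$ vanishes at all weights of finite order near the boundary. A
non-zero bounded function on an annulus has finitely many zeros, so $z(\phi)=0$. Therefore
$z$ kills every $\pi^K\subset\widehat{\Sigma(C_1)}$.

Let $\phi\in\pi^{KN_0}$ have $T_0$-character $\chi$. We have shown that
$\varepsilon_{2,\xi\chi}(\phi\cdot\varepsilon_{3,\xi}f_\xi)=0$ for $\xi$ near the boundary.
This expression is analytic on $V_3\cap\chi^{-1}V_2$, since multiplication by $\phi$ and the
Riesz projectors act on families of locally analytic forms. In each disc this set is the
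complement of at most two smaller open discs, hence connected. So the expression vanishes
throughout.

Now fix $\lambda_3$ with $\varepsilon_3\neq0$, and a regular point $x_3$ over $V_3$ in its
support. Let $\cB$ consist of the $\pi_x^\vee$, for $x$ regular over $V_2$ in the support of
$\varepsilon_2$, as $\lambda_2$ varies. It is large by the proof of Lemma \ref{large}$(1)$,
and Lemma \ref{jacquet} concludes.
\end{proof}

\section{Galois conjugates of ordinary families}\label{S6}

In this section $C_2$ and $C_3$ are ordinary and $\pi_3\in\Sigma(C_3)$ is fixed. We write
$\cA_{\le n}$ for the set of members of $\cA$ of level at most $n$.

\subsection{Colmez's functor}
We use the following known facts. Put $P^+=\mat{\Z_p\smallsetminus0}{\Z_p}01$ and
$s=\mat0110$.

\begin{itemize}
\item[(C1)] Let $V$ be a smooth representation of $G$ over $\mathbb F$, of finite length and
with a central character. Let $V_0$ be a finite $\GL_2(\Z_p)$-stable generating subspace,
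$V^+$ the span of $P^+V_0$, and $V^-=sV^+$. Then $V=V^++V^-$, and $V^+$ is Iwahori stable and
artinian over $\mathbb F[[N_0]]$. The generic fibre $\bD(V)$ of its dual is an \'etale
$(\varphi,\Gamma)$-module, in which $\psi$ is dual to $t$. The functor $\bD$ is exact and
extends to lattices $\Pi^\circ$ with reduction of finite length \cite[Ch.~IV]{Co2}.
\item[(C2)] An \'etale $(\varphi,\Gamma)$-module $D$ and a central character define, exactly
and functorially, a $G$-equivariant sheaf on $\PP^1(\Q_p)$. Its sections over $\Z_p$,
$p^n\Z_p$ and $\Z_p^\times$ are $D$, $\varphi^n(D)$ and $D^{\psi=0}$. The natural map from the
dual of $\Pi^\circ$ to $\bD(\Pi^\circ)$ is the restriction to $\Z_p$ of a $G$-map to the
global sections $\bD(\Pi^\circ)\boxtimes\PP^1$ \cite[Ch.~II and IV]{Co2}.
\item[(C3)] The operator $\gamma-1$ is injective on $D^{\psi=0}$. If $D$ has at most two
generators, so has the $\cO$-module $\bigcap_n\varphi^n(D)$ \cite[Ch.~II and III]{Co1}.
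\item[(C4)] For $\pi\in\Sigma(\omega)$, the closure $\Pi$ of a copy of $\pi_p$ in
$\wM(\omega)$ is absolutely topologically irreducible, by \cite[\S5]{BB}, or by
\cite[\S2]{BE} in slope zero. So a lattice $\Pi^\circ$ has reduction of length at most $4$,
and $\bD(\Pi^\circ)$ has rank at most $2$ \cite{CDP}.
\end{itemize}

\begin{proposition}\label{gain}
Let $c\geq0$. For all but finitely many $\pi\in\Sigma(\omega_1)$, if
$\pi\perp\Sigma(C_2)_{\le n(\pi)-c}$ then $\pi\perp\Sigma(C_2)$.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples $\pi^{(i)}$ of levels $n_i\to\infty$. For each of them
choose a copy of $\pi_p=I^\infty(\xi)$ in $\pi^K$ which is not killed by the module $\cZ$ of
Proposition \ref{ordinary}, with $v(\xi(p))<1$. Let $\Pi$ be its closure. By
\S\ref{SSlarge} we may assume that all the coefficient rings $\cO_i$ have residue field
$\mathbb F$.

\smallskip\noindent\emph{Step 1. A lattice adapted to $\cZ$.}
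We fix $i$ and view $\cZ$ in the dual $\Pi^*$. By irreducibility, the closed
$\cO_i[G]$-span of a non-zero bounded subset of $\Pi^*$ is dual to a lattice. Let $D_1$ be the
$(\varphi,\Gamma)$-module of the lattice obtained from $\cZ$. Let $D_0\subset D_1$ be the
\'etale submodule generated by $\Res_{\Z_p^\times}\cZ$. Since $\cZ$ is $T$-stable, its image in
$(D_1/D_0)\boxtimes\PP^1$ is supported on $\{0,\infty\}$. By (C3) the sections with this
support form an $\cO_i$-module with at most four generators. So they are killed by
$Q_i(\gamma-1)$, for a distinguished polynomial $Q_i$ of degree $4$. Put
$\cZ_i=Q_i(\gamma-1)\cZ\subset\Pi^*$.

We claim that $\cZ_i\ne0$. Otherwise $\cZ$ has finite rank on $\Pi$, and its span contains a
$T$-eigenfunctional $\lambda\ne0$. By Proposition \ref{ordinary}$(3)$ its $t$-eigenvalue has
absolute value $1$. So $\lambda$ does not factor through the fibres of $I^\infty(\xi)$ at $0$
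and $\infty$. On $C_c^\infty(\Q_p^\times)$ it is then a non-zero Haar integral against a smooth
character, and $v(\lambda(1_{1+p^r\Z_p}))=-r+O(1)$. But $\xi(p)^r1_{1+p^r\Z_p}$ is a translate
of $1_{\Z_p}$, and $\lambda$ is bounded. This contradicts $v(\xi(p))<1$.

Let $\Pi_i^\circ$ be the lattice obtained from $\cZ_i$. As $\cZ_i$ maps into
$D_0\boxtimes\PP^1$, we have $\bD(\Pi_i^\circ)\subset D_0$. In a quotient of $D_0$ killed by the
maximal ideal, $Q_i(\gamma-1)=(\gamma-1)^4$ is injective on sections over $\Z_p^\times$. So
$\Res_{\Z_p^\times}\cZ_i$ still generates $D_0$. We conclude that
\begin{equation}\label{generates}
\Res_{\Z_p^\times}\cZ_i\ \text{ generates the \'etale $(\varphi,\Gamma)$-module }\ \bD(\Pi_i^\circ).
\end{equation}

\smallskip\noindent\emph{Step 2. The reduction may be taken independent of $i$.}
Let $Q$ be the universal distinguished polynomial of degree $4$, over
$R=\cO[[c_0,\dots,c_3]]$. Let $M^*$ be the dual of the unit ball of $\wM(\omega_1)$; after
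scaling, $\cZ\subset M^*$. Let $M'$ be the closed $R[G]$-span of $Q(\gamma-1)\cZ$ in
$R\widehat\otimes M^*$. It is finitely generated over the noetherian ring $R[[J]]$. Hence
$M'\otimes_R\mathbb F$ is dual to an admissible smooth representation. Specializing $Q$ to
$Q_i$ embeds the reduction of $\Pi_i^\circ$ in this representation.

An admissible representation over $\mathbb F$ has only finitely many subrepresentations of
length at most $4$, since they lie in the fourth step of its socle filtration. Passing to a
subsequence, we may assume that all the $\Pi_i^\circ$ have the same reduction $V$. The
reductions of the $\cZ_i$ are then the same set $\overline\cZ$ of linear forms on $V$.

\smallskip\noindent\emph{Step 3. Subspaces killed by $\overline\cZ$.}
For $a,b>c$ and large $n=n_i$, let $Y_i(a,b)\subset I^\infty(\xi)$ be the space of functions
supported on $p^a\Z_p$ and invariant under translation by $p^{n-b}\Z_p$. It has dimension
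$p^{n-a-b}$, it decreases with $a$ and $b$, and $tY_i(a,b+1)=Y_i(a+1,b)$. Since $\kappa$ has
conductor $p^n$, formula \eqref{action} shows that it is stable under $N_a$, $T_0$ and
$\overline N_b$. The same formula shows that it is fixed pointwise by $\mat1yy1$ for
$y\in p^{n-c-1}\Z_p$. For $g_0=\mat111{-1}$, the group $g_0^{-1}T_{n-c}\,g_0$ consists of such
matrices times scalars close to $1$. So $g_0Y_i(a,b)$ is fixed by $T_{n-c}$. By Proposition
\ref{ordinary}$(2)$ it is killed by $\cZ$, hence by $\cZ_i$.

Let $\overline Y_i(a,b)\subset V$ be the reduction of $Y_i(a,b)\cap\Pi_i^\circ$, and put
\[
Y(a,b)=\bigcap_{i_0}\sum_{i\geq i_0}\overline Y_i(a,b).
\]
The sums are infinite dimensional and stable under a fixed open subgroup, so they stabilize
by admissibility. Thus $Y(a,b)$ is infinite dimensional. These spaces have the monotonicity
and stability properties of the $Y_i(a,b)$, they are shifted by $t$ in the same way, and
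$\overline\cZ$ kills $g_0Y(a,b)$.

\smallskip\noindent\emph{Step 4. There are $g\in G$ and an infinite dimensional $P^+$-stable
$Y\subset V$ such that $\overline\cZ$ kills $gY$.}
Suppose first that $Y(a,b)\cap V^-$ is finite for some $a,b$. As $V/V^-$ is a quotient of
$V^+$, the space $Y(a,b)$ is artinian over $\mathbb F[[N_a]]$. So $Y(a,b')$ is independent of
$b'$ for large $b'$. It is then $t$-stable, because $tY(a,b'+1)=Y(a+1,b')\subset Y(a,b')$. We
take $Y=t^{-a}Y(a,b')$.

Otherwise fix $b$. The spaces $Y(a,b)\cap V^-$ are infinite dimensional and artinian over
$\mathbb F[[\overline N_b]]$, so for large $a$ they are equal to one space $Y^-$. It is stable
under $t^{-1}$ by the same argument, and we take $Y=st^bY^-$.

\smallskip\noindent\emph{Step 5. Conclusion.}
By the Iwasawa decomposition, a power of $t$ moves any finite subset of $V$ into $V^+$. So
$Y\cap V^+$ is infinite dimensional and $P^+$-stable. The generic fibre of its dual is a
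non-zero quotient $D'$ of $\bD(V)$. The kernel is a subspace stable under $\Gamma$ and $\psi$,
hence under $\varphi$ by a dimension count. So $D'$ is an \'etale $(\varphi,\Gamma)$-module. By
Step 4 the image of $\overline\cZ$ in $D'\boxtimes\PP^1$ vanishes on the open set $g\Z_p$.
Since $\overline\cZ$ is $T$-stable, it vanishes on all of $\Q_p^\times$. This contradicts
\eqref{generates}.
\end{proof}

\subsection{Induction on the level}
The sets $\cA^+$ have a weaker property of the same kind.

\begin{lemma}\label{nogain}
Let $\cA\subset\Sigma(\omega_1)$ be large of type $C_1$, and put
$\cA'=\cA^+\cap\Sigma(\omega_1)$. For all but finitely many $\pi\in\Sigma(\omega_2)$, if
$\cA'_{\le n(\pi)}\perp\pi$ then $\cA^+\perp\pi$.
\end{lemma}

\begin{proof}
Let $\cN$ be as in Proposition \ref{plus}. The closed $J$-stable spaces
$\cN_m=\{\psi\in\wM(\omega_2):\psi\cdot\pi_3^{KJ_m}\subset\cN\}$ decrease, so they stabilize at
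some $m$. Then $\cN_m$ is $G$-stable, and $\cA^+\perp\pi$ is equivalent to
$\pi^K\subset\cN_m$.

Let $n=n(\pi)$ be large, let $\psi\in\pi^K$ have component $1_{p^m\Z_p}$ at $p$, and let
$h\in\pi_3^{KJ_m}$ be a $T_0$-eigenvector. Then $\psi h$ is fixed by $N_m$ and
$\overline N_{n-m}$, and it is a $T_0$-eigenvector whose $\kappa$ has conductor $p^n$. Up to a
twist, $t^{-m}(\psi h)$ therefore transforms under $\Gamma_0(p^n)$ by a primitive character. By
the theory of new vectors, all the constituents of $\psi h$ are principal series of level $n$.
So the hypothesis gives $\psi\in\cN_m$. These $\psi$ generate $\pi^K$ under $G$.
\end{proof}

\begin{proposition}\label{conj}
Let $\cA'$ be either $\Sigma(C_1)$ with $C_1$ ordinary, or a set as in Lemma \ref{nogain}. If
$\cA'\perp\Sigma(C_2)$, there is an open subgroup $\mathfrak G\subset\Gal(\overline\Q/\Q)$ such
that $\mathfrak G\cA'\perp\Sigma(C_2)$ and $\cA'\perp\mathfrak G\Sigma(C_2)$.
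\end{proposition}

\begin{proof}
Put $\cB=\Sigma(C_2)$. There is an $n_0$ such that, for all $n\geq n_0$:
\begin{itemize}
\item[(i)] if $\pi\in\Sigma(\omega_1)_{\le n+1}$ and $\pi\perp\cB_{\le n}$, then $\pi\perp\cB$;
\item[(ii)] if $\pi\in\Sigma(\omega_2)_{\le n}$ and $\cA'_{\le n}\perp\pi$, then $\cA'\perp\pi$.
\end{itemize}
Indeed (i) is Proposition \ref{gain} with $c=1$. Statement (ii) is Lemma \ref{nogain}, or
Proposition \ref{gain} with $C_1$ and $C_2$ exchanged. The finitely many exceptional $\pi$ are
covered by increasing $n_0$.

Let $\mathfrak G$ fix $\omega_1,\omega_2,\pi_3$ and each member of $\cB_{\le n_0}$, and let
$\sigma\in\mathfrak G$. Periods are finite sums with rational coefficients, so applying $\sigma$
to both sides preserves the relation $\perp$. Hence $\sigma\cA'\perp\cB_{\le n}$ for $n=n_0$.
Suppose that this holds for some $n\geq n_0$. By (i), $\sigma\cA'_{\le n+1}\perp\cB$. In
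particular $\cA'_{\le n+1}\perp\sigma^{-1}\cB_{\le n+1}$. By (ii),
$\cA'\perp\sigma^{-1}\cB_{\le n+1}$, which is the assertion for $n+1$. Thus $\sigma\cA'\perp\cB$
and $\cA'\perp\sigma^{-1}\cB$.
\end{proof}

\section{Proof of the non-vanishing property}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be as in \S\ref{SStypes} and suppose that $\cL=0$. By Proposition \ref{interp}$(2)$ the
period vanishes on $\Sigma(C_1)\times\Sigma(C_2)\times\Sigma(C_3)$.

Assume first that two of the families, say $C_1$ and $C_2$, are non-ordinary. Then
$\cA_1=\Sigma(C_1)$ is large. Proposition \ref{halo} provides $\pi_3$ and a large $\cB$ with
$\cA_1^+\perp\cB$. This contradicts Corollary \ref{key}.

In the remaining case we can number the families so that $C_2$ and $C_3$ are ordinary, $C_2$
has no CM, and $C_1$ is either non-ordinary or without CM. Fix $\pi_3\in\Sigma(C_3)$. We choose
the open subgroups below to fix a member of each $\Sigma(C_i)$, so that they preserve types.

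There is a large set $\cA_1$ of type $C_1$ with $\cA_1\perp\Sigma(C_2)$. If $C_1$ is
non-ordinary we take $\Sigma(C_1)$. If it is ordinary we take $\mathfrak G\Sigma(C_1)$, using
Proposition \ref{conj} and Lemma \ref{large}$(2)$. The continuous forms $\cZ$ of Proposition
\ref{ordinary} then kill $\widehat{\cA}_1$, so $\cA_1^+\perp\Sigma(C_2)$. By Proposition
\ref{conj} and Lemma \ref{nogain} we get $\cA_1^+\perp\cA_2$, where $\cA_2$ is
$\mathfrak G'\Sigma(C_2)$ minus a finite set, for an open subgroup $\mathfrak G'$. This set is
large by Lemma \ref{large}$(2)$, which again contradicts Corollary \ref{key}.

So $\cL\neq0$. As $C_1\times C_2\times C_3$ is smooth and connected, the zero locus of $\cL$ is a
nowhere dense analytic subset. The last assertion follows from Proposition \ref{interp}$(1)$.
\end{proof}

In particular $\cL$ is non-zero on every product of discs, where the balanced arithmetic points
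of \cite{GS} are Zariski dense. At such a point with $\cL\ne0$, the interpolation formula of
\cite{GS} forces both the Euler factors and the period to be non-zero. This gives $(B)$ of the
introduction.

\begin{example}\label{CM}
Let $F$ be an imaginary quadratic field in which $p$ splits, let $r$ be an odd inert prime, and
let $B$ have discriminant $r$. Let $C_1$ be any family with maximal tame level and
$\omega_1=1$. Choose a Hecke character $\psi_2$ of $F$ of infinity type $z/|z|$ with
$\psi_{2,r}\ne\psi_{2,r}^c$. Choose a finite order character $\chi$, trivial on the ideles of
$\Q$, with $\chi_r=\psi_{2,r}/\psi_{2,r}^c$, and put $\psi_3=\psi_2^{-1}\chi$. Twisting $\psi_2$
and $\psi_3$ by characters of the anticyclotomic $\Z_p$-extension, which are trivial at $r$,
gives CM families $C_2$ and $C_3$.

At a balanced point with even weights, $L(s,\Pi_x)$ is the product of the Rankin $L$-functions
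of $\pi_{x_1}$ twisted by the specializations of $\psi_2\psi_3$ and $\psi_2\psi_3^c$. The first
character is non-trivial at $r$ and the second is trivial there. By \cite{Tu} their local signs
at $r$ are opposite, so (H) holds. Suppose that $\pi_{x_1,p}$ is a principal series. For the
first character, $\infty$ is then the only place at which the toric functional lives on the
division algebra. So the first factor has global sign $-1$, and $L(1/2,\Pi_x)=0$. These points
are Zariski dense, so $\cL=0$ by Proposition \ref{interp}$(1)$.
\end{example}

\end{document}
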